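\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}

\begin{document}
\title[Blowup for the mass critical gKdV with Brownian data]{Finite time blowup for the mass critical generalized KdV equation on the circle with Brownian initial data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the focusing quintic generalized KdV equation on the circle with Brownian loop initial data. The Gibbs measure with an $L^2$ cutoff is known to be finite, and the flow to be almost surely global, when the cutoff does not exceed the $L^2$ norm of the ground state. We prove that this threshold is sharp for the dynamics: above it, solutions blow up in finite time with positive probability. Slightly above the threshold, we show moreover that the Gibbs measure, although infinite, gives finite mass to the data which survive until any fixed positive time.
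\end{abstract}
\maketitle

\section{Introduction}
\subsection{Main results and background}
We consider real-valued solutions of the focusing quintic generalized Korteweg--de Vries equation (gKdV) on $\T=\R/\mathbb Z$,
\begin{equation}\label{gkdv}
\begin{cases}
u_t+(u_{xx}+u^5)_x=0,\quad (t,x)\in\R\times\T,\\
u(0,x)=u_0.
\end{cases}
\end{equation}
Our aim is to decide what happens to solutions with Gibbs-type random data once the Gibbs measure ceases to be normalizable.

Equation \eqref{gkdv} conserves
\begin{itemize}
\item the mean $\int u$, which we always take to be zero,
\item the mass $M(u)=\int u^2$,
\item the energy $E(u)=\frac12\int u_x^2-V(u)$, where $V(u)=\frac16\int u^6$.
\end{itemize}
It is invariant under $u\mapsto -u$ and $u(t,x)\mapsto u(-t,-x)$. On the line, the scaling symmetry preserves the mass, and the ground state
\[
Q(y)=\bigl(3\operatorname{sech}^2(2y)\bigr)^{1/4},\qquad Q''+Q^5=Q,\qquad E(Q)=0,
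\]
provides the threshold for global existence in $H^1$ \cite{W83}.

Fix an inverse temperature $\beta>0$. Let $g_k,g_k'$ be independent standard real Gaussians, and let $\mu$ be the law of the Brownian loop
\begin{equation}\label{loop}
Y(x)=\sqrt{\frac2\beta}\,\sum_{k\ge1}\frac{g_k\cos 2\pi kx+g_k'\sin 2\pi kx}{2\pi k}.
\end{equation}
Almost surely $Y\notin H^{1/2}(\T)$, so these data have infinite energy. The Gibbs measure, formally $e^{-\beta E}du$, is the $\sigma$-finite measure
\[
d\rho=e^{\beta V(u)}\,d\mu .
\]
By work of Lebowitz, Rose and Speer \cite{LRS} and of Oh, Sosoe and Tolomeo \cite{OST}, the quantity $\rho(\|u\|_{L^2}\le R)$ is finite if and only if $R\le\|Q\|_{L^2(\R)}$. Completing a program begun by Bourgain \cite{B94}, Chapouto and Kishimoto \cite{CK} proved that \eqref{gkdv} is locally well-posed in a space of full $\mu$-measure, and almost surely globally well-posed on $\{\|u\|_{L^2}\le\|Q\|_{L^2}\}$.

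The idea that the divergence of the partition function reflects the formation of singularities goes back to \cite{LRS}, in the setting of the Schr\"odinger equation. However, an infinite invariant measure is compatible with global existence, and the works above leave open whether solutions of \eqref{gkdv} break down when $R>\|Q\|_{L^2}$. We show that they do. Here is a first form of our result; the precise one is Theorem \ref{thm:main}.

\begin{thm}\label{thm:intro}
Let $R>\|Q\|_{L^2(\R)}$. With positive probability, the Brownian loop \eqref{loop} satisfies $\|Y\|_{L^2}\le R$ and the solution of \eqref{gkdv} with data $Y$ blows up in finite time.

If $R$ is close enough to $\|Q\|_{L^2(\R)}$, then for every $\tau>0$ the set of data with $\|u_0\|_{L^2}\le R$ whose solution exists beyond time $\tau$ has finite Gibbs measure.
\end{thm}

\begin{rem}
Together with \cite{CK}, this shows that almost sure global well-posedness under the cutoff $R$ holds if and only if the Gibbs measure is normalizable. The second statement says that, near the threshold, the divergence of the partition function comes entirely from solutions which blow up in arbitrarily short time.
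\end{rem}

\begin{rem}
We do not determine the exact blowup rate, nor whether blowup above the threshold has probability one.
\end{rem}

\subsection{Comparison with previous results}
\subsubsection{Blowup on the line}
Merle \cite{Me} proved that $H^1(\R)$ solutions with negative energy and mass slightly above $M(Q)$ blow up in finite or infinite time. Martel and Merle \cite{MM02} obtained finite time blowup when the data also decay on the right. For such data, Martel, Merle and Rapha\"el \cite{MMR1} identified the stable rate $\|u_x\|_{L^2}\sim (T-t)^{-1}$, at which the soliton escapes to infinity. Other rates are produced by tails \cite{MMR3,Man}, and Martel and Pilod \cite{MP1,MP2} constructed solutions which blow up at a finite point.

These results concern finite energy solutions, and they use that radiation moves to the left and never returns. On the circle it does return. We are not aware of a published finite time blowup result for \eqref{gkdv} on $\T$ in any class of data.

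\subsubsection{Blowup with random data}
If blowup is stable in a space which carries a Gaussian measure of full support, it occurs with positive probability. A recent example is the supercritical defocusing Schr\"odinger equation on $\T^{12}$ with very regular Gaussian data \cite{OAI}. Stability in $H^1$ would not suffice here, since $\mu(H^1)=0$. Stability under rough random perturbations was proved by Bringmann \cite{Br} for the ODE blowup of a wave equation, and by Fan and Mendelson \cite{FM} for the log-log blowup of the mass critical Schr\"odinger equation.

Our starting point is the idea of \cite{FM}, which builds on \cite{CR}. One writes $u=a+F$, where $a$ contains a soliton at a small scale $\lambda$, and $F$ is rough but spread out. Every pairing of $F$ with the soliton then carries a positive power of $\lambda$, and only the energy of $a$ has to be controlled. In \cite{FM} any positive power of $\lambda$ is negligible. In our problem the term which drives the blowup is itself of size $\lambda$, so the powers must be computed, and one of them is borderline.

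\subsection{An overview of the proof}
Write $u=\lambda^{-1/2}(Q+\epsilon)\bigl(\frac{x-z}{\lambda}\bigr)$. There are three ingredients.
\begin{itemize}
\item \emph{A bounded functional.} We pair $u$ with a periodic primitive of the scaling direction of the soliton. This adapts the $L^1$-type functional of \cite{BSS,MM02}, which was also used at $L^2$ regularity in \cite{DG}. Periodicity forces a sawtooth correction, and since $\int u=0$ this correction produces a positive term of relative size $\lambda$. Substituting the energy, as in the local virial estimate of Merle and Rapha\"el \cite{MR}, leaves a quadratic form in $\epsilon$. We make it coercive by adding the time derivative of a finite rank form.
\item \emph{The ansatz $u=a+F$.} We show that if the functional does not increase quickly, then the energy is at least $c\lambda^{-1}$, up to a single term linear in $F$. For Brownian $F$ that term has typical size $\lambda^{-1}$, but its mean is zero. A Gaussian transport inequality then shows that such configurations have finite Gibbs measure.
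\item \emph{Invariance.} A bounded functional cannot increase quickly for long. Hence a solution which survives must visit this set of finite measure, and invariance bounds the measure of the survivors. This variant of Bourgain's argument \cite{B94} takes the place of the I-method in \cite{CR,FM}.
\end{itemize}

\subsection{Organization of the paper}
Section \ref{sec:pre} collects preliminaries. Section \ref{sec:data} states the precise theorem and the main lemma. Section \ref{sec:lin} treats the linearized problem, and Section \ref{sec:energy} contains the energy estimates. The proofs are completed in Section \ref{sec:proof}.

\subsection{Notation}
We write $(f,g)=\int_\R fg$, and $\mathcal S$ for the real Schwartz class. We set
\[
\Lambda=\tfrac12+y\partial_y,\qquad L=-\partial_y^2+1-5Q^4,\qquad \kappa=\tfrac12\int_\R Q .
\]
For a function $u$ on $\T$, $0<\lambda\le1$ and $z\in\T$, we define
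\[
u^{\lambda,z}(y)=\lambda^{1/2}u(z+\lambda y)\quad(y\in\R),\qquad I_\lambda=\bigl[-\tfrac1{2\lambda},\tfrac1{2\lambda}\bigr].
\]
If $u$ is bounded in $L^2(\T)$ and $f\in\mathcal S$, the region outside $I_\lambda$ contributes $O(\lambda^{10})$ to $(u^{\lambda,z},f)$. The constants $c,C>0$ may change from line to line. Those in probabilistic estimates may depend on $\beta$.

\section{Preliminaries}\label{sec:pre}
\subsection{Local theory and invariance}
Let $X$ be the space of real mean-zero functions with $\|u\|_X=\|\langle k\rangle^s\hat u(k)\|_{\ell^p}<\infty$. We fix $2<p<\infty$ and take $s<1-\frac1p$ close to $1-\frac1p$. Then $\mu(X)=1$, and on mean-zero functions $H^s\subset X\subset H^{2/5}\subset L^6$. Let $\Pi_N$ be the projection to frequencies $|k|\le N$.

\begin{thm}[Chapouto--Kishimoto \cite{CK}]\label{thm:lwp}
Equation \eqref{gkdv} is locally well-posed in $X$. There are $c,C,\theta>0$ such that, if $K\ge1$ and $\|u_0\|_X\le K$, the solution belongs to $C([-t_K,t_K];X)$ with $t_K=cK^{-\theta}$, and $\|u(t)\|_X\le CK$ there. On this interval the solutions of
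\begin{equation}\label{galerkin}
u^N_t+\bigl(u^N_{xx}+\Pi_N (u^N)^5\bigr)_x=0,\qquad u^N(0)=\Pi_Nu_0,
\end{equation}
converge to $u$ in $C_tL^6_x$.
\end{thm}

In \cite{CK} these facts are obtained after the spatial translation by $5\int_0^t\!\int u^4$, by a contraction argument in a Fourier restriction space, where uniqueness holds. The last statement is the approximation step in their implementation of Bourgain's argument. Undoing the translation gives the form above.

In particular, solutions conserve mass and satisfy \eqref{gkdv} in $H^{-3}$. We write $\Phi_t$ for the flow and $(-T_-,T_+)$ for the maximal interval of existence. If $T_+<\infty$, then $\|u(t)\|_X\to\infty$ as $t\uparrow T_+$.

\begin{lem}\label{lem:inv}
For every $t>0$ and every Borel function $G\ge0$,
\[
\int_{\{T_+>t\}}G(\Phi_tu)\,d\rho(u)\le\int G\,d\rho .
\]
\end{lem}
\begin{proof}
The flow $\Phi^N_t$ of \eqref{galerkin} preserves the energy and Lebesgue measure on $\Pi_NX$. Let $G\ge0$ be bounded and continuous on $L^6$, with bounded support, and let $t\le t_K$. By Fatou's lemma,
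\begin{align*}
\int_{\|u\|_X\le K}G(\Phi_tu)\,d\rho
&\le\liminf_{N\to\infty}\int G(\Phi^N_t\Pi_Nu)e^{\beta V(\Pi_Nu)}d\mu\\
&=\liminf_{N\to\infty}\int G(\Pi_Nu)e^{\beta V(\Pi_Nu)}d\mu=\int G\,d\rho .
\end{align*}
Since $\rho$ is finite on bounded subsets of $L^6$, this extends to all Borel $G\ge0$. Thus $\Phi_t$ maps the restriction of $\rho$ to $\{\|u\|_X\le K\}$ to a measure which is at most $\rho$.

For general $t$, iterate this over steps of length at most $t_K$, on the set of data whose solution has norm at most $K$ on $[0,t]$. Then let $K\to\infty$.
\end{proof}

\subsection{Random data preliminaries}
The random variables $\|Y\|_X$ and $\|Y\|_{C^{1/4}}$ have Gaussian tails, and $\mathbb P(M(Y)\le r)>0$ for all $r>0$. The Cameron--Martin space of $\mu$ consists of the mean-zero $h\in H^1(\T)$, with squared norm $\beta\|h_x\|_{L^2}^2$.

The next lemma is the dual form of Talagrand's inequality \cite{Ta}. We use it in the way that the Bou\'e--Dupuis formula is used in \cite{BG}.

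\begin{lem}\label{lem:gauss}
Let $\Psi:X\to[-\infty,\infty)$ be Borel and let $G\in L^1(\mu)$. Suppose that for $\mu$-almost every $Y$ and every mean-zero $h\in H^1$,
\[
\Psi(Y+h)-\tfrac\beta2\|h_x\|_{L^2}^2\le G(Y).
\]
Then $\int e^\Psi d\mu\le\exp(\mathbb E\,G)$.
\end{lem}
\begin{proof}
We may assume that $\Psi$ is bounded above and that $Z=\int e^\Psi d\mu>0$. Let $\nu=Z^{-1}e^\Psi\mu$. Talagrand's inequality on Wiener space \cite{FU} provides a pair $(Y,h)$ with $Y\sim\mu$, $Y+h\sim\nu$ and
\[
\tfrac\beta2\,\mathbb E\|h_x\|_{L^2}^2\le\int\log\frac{d\nu}{d\mu}\,d\nu=\mathbb E\,\Psi(Y+h)-\log Z .
\]
Hence $\log Z\le\mathbb E\,G$.
\end{proof}

\subsection{The ground state and the geometric decomposition}
We have $\int Q^5=2\kappa$, $\int\Lambda Q=-\kappa$, and
\begin{equation}\label{alg}
LQ'=0,\quad L\Lambda Q=-2Q,\quad (Q,\Lambda Q)=0,\quad (Q',y\Lambda Q)=\|\Lambda Q\|_{L^2}^2 .
\end{equation}
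The polynomially bounded solutions of $Lh=0$ are the multiples of $Q'$. If $r\in\mathcal S$ is odd and $(r,Q')=0$, then $Lg=r$ has an odd solution $g\in\mathcal S$.

The negative eigenvalues of the P\"oschl--Teller operator $L-1$ are $-9$ and $-1$, with eigenfunctions $Q^3$ and $Q'$. Therefore
\begin{equation}\label{odd}
\int h'^2-5Q^4h^2\ \ge\ -\frac{(h,Q')^2}{\|Q'\|_{L^2}^2}\qquad\text{for odd }h\in H^1(\R).
\end{equation}
We also use the virial estimate of Martel and Merle \cite[Proposition 4]{MM00}, restated in the proof of \cite[Lemma 3.4]{MMR1}: if $h\in H^1(\R)$ and $(h,Q)=(h,y\Lambda Q)=0$, then
\begin{equation}\label{virial}
\int 3h'^2+h^2-5Q^4h^2+20yQ^3Q'h^2\ \ge\ c\|h\|_{H^1}^2 .
\end{equation}

\begin{lem}\label{lem:var}
For every $\gamma>0$ there is $\alpha>0$ with the following property. If $a\in H^1(\T)$ has mean zero, $M(a)\le M(Q)+\alpha$ and $E(a)<\alpha\|a_x\|_{L^2}^2$, then for some $\sigma=\pm1$, $\lambda$ and $z$,
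\[
\lambda+\|\sigma a^{\lambda,z}-Q\|_{H^1(I_\lambda)}\le\gamma .
\]
\end{lem}
\begin{proof}
Consider a sequence $a_n$ satisfying the hypotheses with $\alpha_n\to0$. Each $a_n$ vanishes at some point $x_n$. Restrict $a_n$ to $[x_n,x_n+1]$ and extend it by zero to $\R$.

Optimizing sequences for the sharp Gagliardo--Nirenberg inequality are compact up to symmetries (\cite{W86}; see also \cite[Lemma 1]{Me}). So after scaling by $\lambda_n=\|Q'\|_{L^2}/\|a_n'\|_{L^2}$, translating and changing signs, these functions converge to $Q$ in $H^1(\R)$. They are supported in intervals of length $1/\lambda_n$. As $Q>0$, these intervals eventually contain any given compact set.

Hence $\lambda_n\to0$. Moreover, for $K$ and $n$ large, the part of a period which lies outside $[-K,K]$ carries little $H^1$ norm. The claim follows by periodicity.
\end{proof}

For $u\in L^2(\T)$ define
\[
d(u;\sigma,\lambda,z)=\lambda+\|\sigma u^{\lambda,z}-Q\|_{L^2(I_\lambda)},\qquad d(u)=\inf_{\sigma,\lambda,z}d(u;\sigma,\lambda,z).
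\]
The function $d$ is $1$-Lipschitz on $L^2(\T)$.

\begin{lem}\label{lem:mod}
There are $\delta_1>0$ and continuous functions $\sigma,\lambda,z$ on $\{d<\delta_1\}$ such that $v=\sigma u^{\lambda,z}$ and $\epsilon=v-Q$ satisfy
\begin{equation}\label{orth}
(\epsilon,\Lambda Q)=(\epsilon,y\Lambda Q)=0 .
\end{equation}
Whenever $d_1=d(u;\sigma_1,\lambda_1,z_1)<\delta_1$, we have $\sigma=\sigma_1$ and
\[
|\lambda/\lambda_1-1|+\operatorname{dist}(z,z_1)/\lambda_1\lesssim d_1 .
\]
The parameters are $C^1$ along solutions of \eqref{gkdv}.
\end{lem}
\begin{proof}
Rescale by $(\sigma_1,\lambda_1,z_1)$, and view the two pairings in \eqref{orth} as a function of the new scale and position near $(1,0)$. This function is $O(d_1)$-close in $C^2$ to the one obtained by replacing $u$ with $Q$. By \eqref{alg}, the latter vanishes at $(1,0)$ and has differential $\|\Lambda Q\|_{L^2}^2\mathrm{Id}$ there. So there is a unique zero in a fixed neighborhood, and it lies at distance $O(d_1)$.

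Two admissible triples describe solitons which are $O(\delta_1)$-close in $L^2(\T)$. For $\delta_1$ small they have the same sign and nearby parameters, and so lead to the same zero. Regularity follows from the implicit function theorem, since solutions are $C^1$ in $H^{-3}$.
\end{proof}

On $\{d<\delta_1\}$ we have $(v,Q)\gtrsim1$, so H\"older's inequality gives
\begin{equation}\label{Lq}
\lambda^{-1}\lesssim\|u\|_{L^6}^3,\qquad \lambda^{-3/2}\lesssim\|u\|_{L^5}^5 .
\end{equation}

\section{Preparation of initial data and the main lemma}\label{sec:data}
\subsection{Description of the data and statement of the main result}
For a small constant $\alpha^*>0$, we work in the invariant set
\[
\cB=\{u\in X:\ M(u)\le M(Q)+\alpha^*\}.
\]
Let $\phi\in C_c^\infty(\R)$ satisfy
\begin{equation}\label{phi}
E(\phi)<0,\qquad M(\phi)\le M(Q)+\alpha^*/4 .
\end{equation}
Such profiles exist with $M(\phi)$ arbitrarily close to $M(Q)$: truncate $tQ$ with $t>1$ close to $1$. For small $\lambda_0$ we define, on $[-\frac12,\frac12]$,
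\[
a_0(x)=\lambda_0^{-1/2}\phi(x/\lambda_0)-\lambda_0^{1/2}\int_\R\phi .
\]

\begin{thm}\label{thm:main}
For every $\delta_0>0$ there is $\alpha^*>0$ such that the following hold for every $\beta>0$.
\begin{enumerate}
\item[(i)] For $0<\tau\le1$,
\[
\rho\bigl(\cB\cap\{T_+>\tau\}\bigr)\le\exp(C\tau^{-4/5}).
\]
\item[(ii)] For $\phi$ as in \eqref{phi} and $\lambda_0$ small, with constants depending on $\phi$,
\[
\mathbb P\bigl(M(Y)\le\alpha^*/4\ \text{ and }\ T_+(a_0+Y)>C\lambda_0^{5/2}\bigr)\le e^{-c/\lambda_0}.
\]
\item[(iii)] For every $R>\|Q\|_{L^2}$ and $0<\tau\le1$,
\[
\mu\bigl(\|u_0\|_{L^2}\le R\ \text{ and }\ T_+\le\tau\bigr)\ge\exp(-C_R\tau^{-4/5}).
\]
\item[(iv)] For $\mu$-almost every $u_0\in\cB$, either $T_+=T_-=\infty$ or both are finite. In the second case there are $\sigma=\pm1$, $z(t)$ and $\lambda(t)\to0$ such that, for $t$ close to $T_+$,
\[
\|\sigma u(t)^{\lambda(t),z(t)}-Q\|_{L^2(I_{\lambda(t)})}\le\delta_0 .
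\]
Moreover $\|u(t)\|_{L^6}\to\infty$ as $t\uparrow T_+$, while $\int_0^{T_+}\!\int_\T|u|^5\,dx\,dt<\infty$.
\end{enumerate}
\end{thm}

Theorem \ref{thm:intro} follows from (i) and (iii).

\begin{rem}
Part (ii) is the analogue of the stability theorem of \cite{FM}. The condition on $M(Y)$ holds with probability close to one when $\beta$ is large.
\end{rem}

\begin{rem}
By \eqref{Lq}, part (iv) gives $\int^{T_+}\lambda^{-3/2}dt<\infty$. So the law $\lambda\sim T_+-t$, which is stable for localized data on the line, almost surely does not occur in $\cB$. The bound is compatible with the law $\lambda\sim(T_+-t)^{2/5}$ found in \cite{MP1}.
\end{rem}

\subsection{The main lemma}
\begin{lem}\label{lem:main}
For every small $\delta>0$ there are $\alpha^*,c_1>0$, Borel functions $\cK,\cD$ on $\cB$, and a Borel set $\cC\subset\cB\cap\{d\le C\delta\}$ with the following properties.
\begin{enumerate}
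\item[(a)] The function $\cK$ is bounded, $|\cD(u)|\lesssim(1+\|u\|_{L^6})^{14}$, and $\frac{d}{dt}\cK(u(t))=\cD(u(t))$ for every solution in $\cB$.
\item[(b)] For $A\ge1$ let
\[
\cG_A=\Bigl\{u\in\cC:\ \lambda(u)<A^{-2/5},\ \ \cD(u)\ge A+c_1\int|u|^5\Bigr\}.
\]
Then, for every $\beta>0$,
\begin{equation}\label{static}
\int_{\cB\setminus\cG_A}e^{\|u\|_X}\,d\rho\le\exp(C_\beta A^{4/5}).
\end{equation}
\end{enumerate}
\end{lem}

\section{A corrected local virial estimate}\label{sec:lin}
Let $\cH$ be the Hilbert space of real functions on $\R$ with
\[
\|h\|_\cH^2=\int h'^2+\int h^2e^{-|y|}<\infty .
\]
We have $|h(y)|\lesssim\langle y\rangle^{1/2}\|h\|_\cH$, and $\cH$ embeds compactly in $L^2(e^{-|y|}dy)$. Let $\cH_0$ be the subspace where $(h,Q)=(h,\Lambda Q)=(h,y\Lambda Q)=0$. Define
\begin{align*}
H(h)&=\int h'^2+10\int yQ^3Q'h^2,\\
\cA h&=(Lh)'+\frac{(h,L(\Lambda Q)')}{\|\Lambda Q\|_{L^2}^2}\Lambda Q+\frac{(h,L(y\Lambda Q)')}{\|\Lambda Q\|_{L^2}^2}Q' .
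\end{align*}
The operator $\cA$ generates the linearized flow under the conditions \eqref{orth}. It maps $\cH$ boundedly into $H^{-2}(\R)$, and its adjoint preserves $\mathcal S$. By \eqref{alg}, its range is orthogonal to $Q$, $\Lambda Q$ and $y\Lambda Q$.

By a \emph{finite rank form} we mean $B(h,k)=\sum_{i,j}b_{ij}(h,f_i)(k,f_j)$, with finitely many $f_i\in\mathcal S$ and $b_{ij}=b_{ji}\in\R$.

\begin{prop}\label{prop:lin}
There is a finite rank form $B$ such that, for all $h\in\cH$,
\[
H(h)+2B(\cA h,h)\ge c\|h\|_\cH^2-C\bigl[(h,Q)^2+(h,\Lambda Q)^2+(h,y\Lambda Q)^2\bigr].
\]
\end{prop}

The proof uses the duality between auxiliary functions and stationary measures which is familiar from ergodic optimization; see for instance \cite{TGD}. It reduces the proposition to two facts: $H$ is positive on the kernel of $\cA$, and stationary covariances are carried by this kernel.

\subsection{The kernel}
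Let
\[
S(y)=\int_0^y\Lambda Q=yQ(y)-\frac12\int_0^yQ .
\]
For $y>0$ we have $0<yQ(y)\le\int_0^yQ<\kappa$. Hence $|S|<\kappa/2$ everywhere, and $S(\pm\infty)=\mp\kappa/2$.

The function $S-LS$ is odd and Schwartz, and it is orthogonal to $Q'$ by \eqref{alg}. So there is an odd function $P$ with
\[
LP=S,\qquad P-S\in\mathcal S,\qquad (P,y\Lambda Q)=0 ,
\]
where the last condition is arranged by adding a multiple of $Q'$. Up to such a multiple, $P$ is the profile $A_1$ of \cite{MP1}. Note that $P\in\cH_0$.

\begin{lem}\label{lem:ker}
If $h\in\cH_0$ and $\cA h=0$, then $h\in\R P$. Moreover $H(P)>0$.
\end{lem}
\begin{proof}
Integrating $\cA h=0$ gives $Lh=b_1S+b_2Q+b_3$ for some constants $b_j$. Pairing with $\Lambda Q$ gives $0=-2(h,Q)=-\kappa b_3$. Therefore $h=b_1P-\frac{b_2}2\Lambda Q+b_4Q'$. Pairing with $\Lambda Q$ and $y\Lambda Q$ gives $b_2=b_4=0$.

For the second claim, set
\[
J_1=\int\Bigl(P^2-\frac{\kappa^2}4\Bigr),\qquad J_2=\int\Bigl(SP-\frac{\kappa^2}4\Bigr).
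\]
Multiply $LP=S$ by $yP'$ and by $P$, and integrate by parts. Since $(P,yS')=0$, we get
\begin{align*}
\tfrac12\int P'^2-\tfrac12J_1+\tfrac52\int Q^4P^2+10\int yQ^3Q'P^2&=-J_2,\\
\int P'^2+J_1-5\int Q^4P^2&=J_2 .
\end{align*}
Adding half of the second identity to the first yields $H(P)=-\frac12J_2$.

As $(S,Q')=0$, the value of $J_2$ is unchanged if $P$ is replaced by $P_1=P+bQ'$. Choose $b$ so that $(P_1,Q')=0$, and put $g=P_1-S=P_1''+5Q^4P_1$. Then
\[
J_2=\int\Bigl(S^2-\frac{\kappa^2}4\Bigr)+(P_1,g)-\|g\|_{L^2}^2 .
\]
The first term is negative. The second equals $-\int(P_1'^2-5Q^4P_1^2)$. It is nonpositive, as one sees by applying \eqref{odd} to $P_1$ multiplied by an even cutoff at scale tending to infinity. Thus $J_2<0$.
\end{proof}

\subsection{Stationary covariances}
\begin{lem}\label{lem:stat}
Let $e_n\in\cH$ satisfy $\sum\|e_n\|_\cH^2<\infty$ and
\begin{equation}\label{stat}
\sum_n\bigl[(\cA e_n,f)(e_n,g)+(e_n,f)(\cA e_n,g)\bigr]=0\qquad\text{for all }f,g\in\mathcal S .
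\end{equation}
Then $\cA e_n=0$ for all $n$.
\end{lem}
\begin{proof}
Applying \eqref{stat} to $\cA^*f$ and $\cA^*g$ shows that the sequence $\cA e_n$ satisfies the same identity. This sequence is square summable in $H^{-2}$, so the identity extends to $f,g\in H^5$.

The operator $\cA-(\partial_y-\partial_y^3)$ maps $H^{k+1}$ boundedly to $H^k$. The resolvent of $\partial_y-\partial_y^3$ at $\omega\ge1$ has norm $O(\omega^{-2/3})$ from $H^k$ to $H^{k+1}$. By a Neumann series, for $\omega$ large, $\omega-\cA:H^{k+3}\to H^k$ is invertible for all $-5\le k\le1$. Set
\[
\varphi_n=(\omega-\cA)^{-2}\cA e_n .
\]
This sequence is square summable in $H^4$. It satisfies \eqref{stat} for all $f,g\in L^2$, because the adjoint of $(\omega-\cA)^{-2}$ maps $L^2$ into $H^5$. Each $\varphi_n$ is orthogonal to $Q,\Lambda Q,y\Lambda Q$, because $\cA^*$ annihilates these functions.

Let $\psi(y)=K\tanh(y/K)$. Take $f=\psi g$ and sum over $g$ in an orthonormal basis of $L^2$. This gives $\sum_n(\psi\varphi_n,\cA\varphi_n)=0$. Integration by parts shows that
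\[
-2(\psi\varphi,(L\varphi)')=\int3\psi'\varphi'^2+(\psi'-\psi''')\varphi^2-5\psi'Q^4\varphi^2+20\psi Q^3Q'\varphi^2 .
\]
Now let $K\to\infty$, using dominated convergence in $n$ and $y$. The two rank one terms of $\cA$ drop out in the limit, since $(\varphi_n,y\Lambda Q)=0$ and $(\varphi_n,yQ')=(\varphi_n,\Lambda Q-\frac12Q)=0$. So the left side of \eqref{virial}, summed over $h=\varphi_n$, vanishes. Hence $\varphi_n=0$, and so $\cA e_n=0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:lin}]
For each $B$ there is a compact self-adjoint operator $K_B$ on $\cH_0$, affine in $B$, with
\[
H(h)+2B(\cA h,h)=\|h\|_\cH^2+\langle K_Bh,h\rangle_\cH\qquad(h\in\cH_0).
\]
The positive trace class operators $\Gamma$ on $\cH_0$ with $\operatorname{tr}\Gamma\le1$ form a convex weak-$*$ compact set. The function $1+\operatorname{tr}(K_B\Gamma)$ is affine in each variable and weak-$*$ continuous in $\Gamma$. By the minimax theorem \cite{Si},
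\[
\sup_B\min_\Gamma\bigl[1+\operatorname{tr}(K_B\Gamma)\bigr]=\min_\Gamma\sup_B\bigl[1+\operatorname{tr}(K_B\Gamma)\bigr].
\]
Write $\Gamma=\sum e_n\otimes e_n$. The supremum on the right is infinite unless \eqref{stat} holds. If it holds, Lemmas \ref{lem:ker} and \ref{lem:stat} show that $\Gamma=t\,P\otimes P/\|P\|_\cH^2$ with $0\le t\le1$. The supremum is then at least
\[
1-t+tH(P)/\|P\|_\cH^2\ \ge\ \min\bigl(1,H(P)/\|P\|_\cH^2\bigr)>0 .
\]
So some $B$ satisfies $1+\operatorname{tr}(K_B\Gamma)\ge c>0$ for all $\Gamma$. Taking $\Gamma=h\otimes h$ with $\|h\|_\cH=1$ gives coercivity on $\cH_0$. The stated inequality follows, since the form is bounded on $\cH$ and $\cH_0$ is defined by the three functionals on its right side.
\end{proof}

\section{Energy estimates}\label{sec:energy}
\subsection{Construction of the functional}
Let $u$ be a solution in $\cB\cap\{d<\delta_1\}$, and use the notation of Lemma \ref{lem:mod}. Put
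\[
m=(\epsilon,Q),\qquad \xi=\lambda^2\dot\lambda,\qquad \zeta=\lambda^2\dot z-1,\qquad N(\epsilon)=v^5-Q^5-5Q^4\epsilon .
\]
We have $\lambda^3v_t=\xi\Lambda v+\zeta v_y-(v_{yy}-v+v^5)_y$ on $\R$. Hence, for $f\in\mathcal S$,
\begin{equation}\label{eps}
\begin{aligned}
\lambda^3\frac{d}{dt}(\epsilon,f)={}&-(\epsilon,Lf')+\xi(\Lambda Q,f)+\zeta(Q',f)\\
&-\xi(\epsilon,\Lambda f)-\zeta(\epsilon,f')+(N(\epsilon),f').
\end{aligned}
\end{equation}
Taking $f=\Lambda Q$ and $f=y\Lambda Q$ gives a linear system for $(\xi,\zeta)$ with matrix $\|\Lambda Q\|_{L^2}^2\mathrm{Id}+O(\delta_1)$. So $\xi$, $\zeta$ and the right side of \eqref{eps} are continuous functions of $u\in L^6$, of size $O(1+\|u\|_{L^6}^5)$.

Let $\Sigma_\lambda$ be the odd function on $\T$ with
\[
\Sigma_\lambda'(x)=\kappa+\sum_{k\in\mathbb Z}\frac1\lambda\Lambda Q\Bigl(\frac{x+k}\lambda\Bigr).
\]
It is well defined because $\int\Lambda Q=-\kappa$, and it is bounded uniformly in $\lambda$. We also have $\partial_\lambda\Sigma_\lambda=-\sum_k\lambda^{-1}(y\Lambda Q)(\frac{x+k}\lambda)$. Define
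\[
\cJ(u)=\int_\T\sigma u(x)\,\Sigma_\lambda(x-z)\,dx .
\]
When we differentiate $\cJ$ and unfold the sums, the terms containing $\dot\lambda$ and $\dot z$ are
\[
-\dot\lambda\lambda^{-1/2}(v,y\Lambda Q)-\dot z\lambda^{-1/2}(v,\Lambda Q)-\kappa\dot z\int_\T\sigma u .
\]
They vanish by \eqref{orth} and the mean-zero condition. We are left with the exact identity
\begin{equation}\label{J}
\lambda^{5/2}\frac{d\cJ}{dt}=(v,(\Lambda Q)'')+(v^5,\Lambda Q)+\kappa\lambda\int_{I_\lambda}v^5 .
\end{equation}

Fix a smooth function $\vartheta$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. With $B$ from Proposition \ref{prop:lin}, define
\[
\cK(u)=\vartheta\Bigl(\frac{\lambda^4+m^2}{\delta^4}\Bigr)\bigl(\cJ(u)+\lambda^{1/2}B(\epsilon,\epsilon)\bigr)\quad\text{on }\cB\cap\{d<\delta_1\},
\]
and set $\cK=0$ on the rest of $\cB$. We require $\alpha^*\le\delta^2$. Since
\[
\|\epsilon\|_{L^2(I_\lambda)}^2=M(u)-M(Q)-2m+O(\lambda^{10}),
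\]
the cutoff is supported in $\{d\le C\delta\}$. For $\delta$ small this set lies in $\{d\le\delta_1/2\}$, so $\cK$ is $C^1$ along all solutions in $\cB$.

The function $\cK$ is bounded. Its derivative $\cD(u)$ is given by \eqref{eps}, \eqref{J} and the chain rule. It is $O(\lambda^{-3}(1+\|u\|_{L^6}^5))$ on the support of the cutoff and zero elsewhere. With \eqref{Lq}, this proves part (a) of Lemma \ref{lem:main}. We set
\[
\cC=\{u\in\cB:\ d(u)<\delta_1,\ \lambda^4+m^2<\delta^4\}.
\]

\subsection{Estimates under the ansatz $u=a+F$}
Define the linear functional
\[
\ell_{\lambda,z}(F)=\lambda^{-2}(F^{\lambda,z},Q'')=\lambda^{-3/2}\int_\R F(z+\lambda y)Q''(y)\,dy .
\]

\begin{prop}\label{prop:energy}
Given $\delta$, there are $\alpha^*,\eta,c_1>0$ with the following property. Let $u=a+F\in\cB$, where $a\in H^1(\T)$ has mean zero and $\|F\|_{L^\infty}\le\eta$. Set
\[
\cE=\tfrac12\|a_x\|_{L^2}^2-V(u).
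\]
If $u\notin\cC$, then
\begin{equation}\label{far}
\cE\ge c\|a_x\|_{L^2}^2-C .
\end{equation}
If $u\in\cC$, then, with $\cD_+=\max(\cD(u),0)$,
\begin{align}
\cE&\ge c\|a_x\|_{L^2}^2-C\lambda^{-2},\label{crude}\\
\cE&\ge\sigma\ell_{\lambda,z}(F)+c_1\Bigl(\|a_x\|_{L^2}+\lambda^{-1}+\lambda^{1/2}\int|u|^5\Bigr)-\lambda^{1/2}\cD_+-C .\label{sharp}
\end{align}
\end{prop}
\begin{proof}
Let $\gamma\ll\delta^2$ be a small constant to be fixed, and let $\alpha$ be given by Lemma \ref{lem:var}. Choose $\alpha^*\le\min(\alpha/2,\delta^2)$, and $\eta\le\gamma$ so small that $M(a)\le M(Q)+\alpha$ under our hypotheses.

\medskip\noindent\textbf{Case 1: $E(a)\ge\alpha\|a_x\|_{L^2}^2$.}
By the Gagliardo--Nirenberg inequality,
\[
|V(u)-V(a)|+\int|u|^5\lesssim1+\|a_x\|_{L^2}^{3/2}.
\]
This gives \eqref{far}, and hence \eqref{crude} when $u\in\cC$. If $u\in\cC$, then \eqref{Lq} also gives $\lambda^{-1}\lesssim1+\|a_x\|_{L^2}$, and $|\ell_{\lambda,z}(F)|\lesssim\lambda^{-3/2}$. So \eqref{far} implies \eqref{sharp} as well.

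\medskip\noindent\textbf{Case 2: $E(a)<\alpha\|a_x\|_{L^2}^2$.}
In this case implicit constants do not depend on $\gamma$. Lemma \ref{lem:var} gives $d(u)\le2\gamma$, and by symmetry we may assume $\sigma=1$. By Lemma \ref{lem:mod}, the parameters of $u$ satisfy
\[
\lambda+\|a^{\lambda,z}-Q\|_{H^1(I_\lambda)}\lesssim\gamma .
\]
In particular $|m|\lesssim\gamma$, so $u\in\cC$. We also have
\begin{equation}\label{sizes}
\|a_x\|_{L^2}\sim\lambda^{-1},\qquad \int|u|^5\lesssim\lambda^{-3/2},\qquad V(u)\lesssim\lambda^{-2}.
\end{equation}
This proves \eqref{crude}. We prove \eqref{sharp} in four steps.

\medskip\noindent\emph{Step 1: the contribution of $F$.}
Let $w$ equal $a^{\lambda,z}-Q$ on $I_\lambda$, and extend it continuously by constants outside $I_\lambda$. Put
\[
\cN^2=\|w\|_\cH^2+\lambda .
\]
On $I_\lambda$ we have $\epsilon=w+F^{\lambda,z}$ and $|\epsilon|\lesssim\gamma$. On all of $\R$ we have $|\epsilon|\lesssim1$ and
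\[
|F^{\lambda,z}|\le\eta\lambda^{1/2}\le\gamma\cN .
\]
Since $\lambda^{10}\lesssim\gamma\cN^2$, it follows that for $f\in\mathcal S$,
\begin{equation}\label{replace}
\begin{gathered}
(\epsilon,f)=(w,f)+O(\gamma\cN),\qquad (|\epsilon|,|f|)\lesssim\min(\gamma,\cN),\qquad (\epsilon^2,|f|)\lesssim\gamma\cN,\\
(\epsilon^2,f)=(w^2,f)+O(\gamma\cN^2),\qquad (|\epsilon|^3,|f|)\lesssim\gamma\cN^2 .
\end{gathered}
\end{equation}
The Gagliardo--Nirenberg inequality on $I_\lambda$ also gives
\begin{equation}\label{six}
\int_{I_\lambda}\epsilon^6\lesssim\gamma^4\Bigl(\int w'^2+\lambda^2\Bigr)+\eta^6\lambda^2\lesssim\gamma\cN^2 .
\end{equation}

\medskip\noindent\emph{Step 2: the derivative of $\cK$.}
We insert \eqref{replace} in \eqref{eps}, first for $f=\Lambda Q,\,y\Lambda Q$ and then for general $f\in\mathcal S$. This gives $|\xi|+|\zeta|\lesssim\min(\gamma,\cN)$ and
\[
\lambda^3\frac d{dt}(\epsilon,f)=(\cA w,f)+O(\gamma\cN).
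\]
Consequently
\[
\lambda^{5/2}\frac d{dt}\bigl[\lambda^{1/2}B(\epsilon,\epsilon)\bigr]=2B(\cA w,w)+O(\gamma\cN^2).
\]
Next we expand \eqref{J}. We use $(Q''+Q^5,\Lambda Q)=0$, the identity
\[
(\Lambda Q)''+5Q^4\Lambda Q=\Lambda Q+2Q,
\]
the conditions \eqref{orth}, and $\int_{I_\lambda}v^5=2\kappa+O(\gamma)$. Since the cutoff is constant on $\cC$, we obtain
\begin{equation}\label{D}
\lambda^{5/2}\cD=2m+10\int Q^3\Lambda Q\,w^2+2B(\cA w,w)+2\kappa^2\lambda+O(\gamma\cN^2).
\end{equation}

\medskip\noindent\emph{Step 3: the energy.}
We have $2\lambda^2\cE=\int_{I_\lambda}(Q'+w')^2-\frac13\int_{I_\lambda}(Q+\epsilon)^6$ and $E(Q)=0$. The linear terms in the expansion are
\[
-2(w,Q'')-2(\epsilon,Q^5)=-2m+2(F^{\lambda,z},Q'')+O(\lambda^{10}).
\]
By \eqref{replace} and \eqref{six}, it follows that
\begin{equation}\label{E}
2\lambda^2\bigl(\cE-\ell_{\lambda,z}(F)\bigr)=-2m+\int w'^2-5\int Q^4w^2+O(\gamma\cN^2).
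\end{equation}

\medskip\noindent\emph{Step 4: coercivity.}
We add \eqref{D} and \eqref{E}, noting that $10Q^3\Lambda Q-5Q^4=10yQ^3Q'$. By \eqref{orth} and \eqref{replace}, the pairings of $w$ with $Q$, $\Lambda Q$, $y\Lambda Q$ equal $m$, $0$, $0$ up to $O(\gamma\cN)$. For $\gamma$ small, Proposition \ref{prop:lin} gives
\begin{align*}
\lambda^{5/2}\cD+2\lambda^2\bigl(\cE-\ell_{\lambda,z}(F)\bigr)
&=H(w)+2B(\cA w,w)+2\kappa^2\lambda+O(\gamma\cN^2)\\
&\ge c\cN^2-Cm^2 .
\end{align*}
By \eqref{D}, $m^2\lesssim\gamma|m|\lesssim\gamma(\lambda^{5/2}|\cD|+\cN^2)$. We now fix $\gamma$ small enough to conclude that
\[
2\lambda^2\bigl(\cE-\ell_{\lambda,z}(F)\bigr)\ge\tfrac c2\cN^2-\lambda^{5/2}(\cD+|\cD|).
\]
Since $\cN^2\ge\lambda$, this means that $\cE\ge\ell_{\lambda,z}(F)+\frac c4\lambda^{-1}-\lambda^{1/2}\cD_+$. In view of \eqref{sizes}, this proves \eqref{sharp}.
\end{proof}

\section{Proof of the main lemma and the main theorem}\label{sec:proof}
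\subsection{Proof of Lemma \ref{lem:main}}
It remains to prove \eqref{static}. We apply Lemma \ref{lem:gauss} with $\Psi=\beta V(u)+\|u\|_X$ on suitable subsets of $\cB\setminus\cG_A$, and $\Psi=-\infty$ elsewhere.

\medskip\noindent\emph{Step 1: splitting the Brownian loop.}
Let $Y_0$ be the mollification of $Y$ at scale $\min\{1,(\eta/\|Y\|_{C^{1/4}})^4\}$, and let $F=Y-Y_0$. Then $\|F\|_{L^\infty}\le\eta$, and
\[
1+\|Y\|_{L^\infty}+\|Y_0''\|_{L^\infty}+\|F\|_X\lesssim\Xi(Y):=(1+\|Y\|_{C^{1/4}})^9+\|Y\|_X .
\]
Note that $\mathbb E\,\Xi<\infty$.

Suppose that $u=Y+h\in\cB$, where $h\in H^1$ has mean zero, and set $a=h+Y_0$. Then $u=a+F$ is as in Proposition \ref{prop:energy}. Since $\|a\|_{L^2}\lesssim1$,
\[
\tfrac12\|h_x\|_{L^2}^2\ge\tfrac12\|a_x\|_{L^2}^2+\int aY_0''\ge\tfrac12\|a_x\|_{L^2}^2-C\Xi ,
\]
and $\|a\|_X\lesssim\|a_x\|_{L^2}^s$. Therefore
\begin{equation}\label{shift}
\beta V(u)+\|u\|_X-\tfrac\beta2\|h_x\|_{L^2}^2\le-\beta\cE+C\|a_x\|_{L^2}^s+C\Xi(Y).
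\end{equation}

\medskip\noindent\emph{Step 2: no soliton at a small scale.}
Consider the set of $u\in\cB$ such that either $u\notin\cC$, or $u\in\cC$ and $\lambda\ge A^{-2/5}$. By \eqref{far} and \eqref{crude}, the right side of \eqref{shift} is at most $CA^{4/5}+C\Xi(Y)$. By Lemma \ref{lem:gauss}, this set contributes at most $\exp(CA^{4/5})$ to \eqref{static}.

\medskip\noindent\emph{Step 3: a soliton at a small scale.}
On the rest of $\cB\setminus\cG_A$ we have $u\in\cC$, $\lambda<A^{-2/5}$ and $\cD_+\le A+c_1\int|u|^5$. Thus \eqref{sharp} gives
\[
\cE\ge\sigma\ell_{\lambda,z}(F)+c_1(\|a_x\|_{L^2}+\lambda^{-1})-A^{4/5}-C .
\]
To exploit that $Y$ is centered, we freeze the parameters. For each $k\ge0$, divide the set of $(\sigma,\lambda,z)$ with $2^{-k-1}\le\lambda<2^{-k}$ into $O(2^{5k})$ cells. We take $\sigma$ constant on each cell, and $(\lambda,z)$ in a rectangle with sides at most $2^{-3k}$.

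Fix a cell and a point $(\sigma,\lambda_1,z_1)$ in it. Integrating by parts gives $|\ell_{\lambda,z}(Y_0)|\lesssim\|Y_0''\|_{L^\infty}$, and differentiating gives $|\nabla_{\lambda,z}\ell_{\lambda,z}(Y)|\lesssim\lambda^{-5/2}\|Y\|_{L^\infty}$. So throughout the cell,
\[
|\ell_{\lambda,z}(F)-\ell_{\lambda_1,z_1}(Y)|\lesssim\Xi(Y).
\]
Recall that $s<1$. If the parameters of $u$ lie in the cell, the right side of \eqref{shift} is therefore at most
\[
G(Y)=-\beta\sigma\ell_{\lambda_1,z_1}(Y)-c2^k+CA^{4/5}+C\Xi(Y).
\]
The first term has mean zero. By Lemma \ref{lem:gauss}, the cell contributes at most $\exp(CA^{4/5}-c2^k)$ to \eqref{static}. Since $\sum_k2^{5k}e^{-c2^k}<\infty$, summing over the cells completes the proof. \qed

\subsection{Proof of Theorem \ref{thm:main}}
We apply Lemma \ref{lem:main} with $\delta$ small compared with $\delta_0$. Set
\[
W_A(u)=e^{\|u\|_X}\mathbf 1_{\cB\setminus\cG_A}(u).
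\]
By part (a) of the lemma and the definition of $\cG_A$, we have $\cD\ge A+c_1\int|u|^5-CAW_A$ on all of $\cB$. Hence, for $u_0\in\cB$ and $t<T_+$,
\begin{equation}\label{lyap}
At+c_1\int_0^t\!\!\int|u|^5\le2\sup|\cK|+CA\int_0^tW_A(u(t'))\,dt' .
\end{equation}
On the other hand, Lemma \ref{lem:inv} and \eqref{static} give, for all $\tau>0$,
\begin{equation}\label{avg}
\int_\cB\int_0^{\min(\tau,T_+)}W_A(u(t))\,dt\,d\rho(u_0)\le\tau\exp(CA^{4/5}).
\end{equation}

\medskip\noindent\emph{Proof of (i).}
Take $A=1+4\sup|\cK|/\tau$. If $T_+>\tau$, then \eqref{lyap} gives $\int_0^\tau W_A(u(t))\,dt\ge c\tau$. The claim follows from \eqref{avg} and Markov's inequality.

\medskip\noindent\emph{Proof of (ii) and (iii).}
Let $0<r\le\alpha^*$, and suppose that $E(\phi)<0$ and $M(\phi)\le M(Q)+r/4$. We have $M(a_0)\le M(\phi)$ and
\[
E(a_0)=\lambda_0^{-2}E(\phi)+O(\lambda_0^{-1}),\quad \|a_0\|_{L^1}\lesssim\lambda_0^{1/2},\quad \|a_0''\|_{L^1}+\|a_0\|_{L^5}^5\lesssim\lambda_0^{-3/2}.
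\]
For a small constant $\varepsilon=\varepsilon(\phi,r)$, consider the event
\[
\Omega_0=\bigl\{M(Y)\le r/4,\ \|Y\|_{L^\infty}\le\varepsilon\lambda_0^{-1/2}\bigr\}.
\]
The second condition fails with probability at most $e^{-c/\lambda_0}$. On $\Omega_0$ we have $M(a_0+Y)\le M(Q)+r$. By convexity of $V$, we also have $V(a_0+Y)\ge V(a_0)-C\varepsilon\lambda_0^{-2}$ there.

By the Cameron--Martin theorem, the density of the law of $a_0+Y$ with respect to $\mu$, evaluated at the point $a_0+Y$, is
\[
\exp\Bigl(\tfrac\beta2\|a_0'\|_{L^2}^2-\beta\int a_0''Y\Bigr).
\]
On $\Omega_0$ this density is at most $\exp(C\lambda_0^{-2})$. The density with respect to $\rho$ is at most
\[
\exp\bigl(\beta E(a_0)+C\varepsilon\lambda_0^{-2}\bigr)\le\exp(-c\lambda_0^{-2})
\]
on $\Omega_0$, if $\varepsilon$ and $\lambda_0$ are small. Let $\tau=C_1\lambda_0^{5/2}$ with $C_1$ large. By (i),
\[
\mathbb P\bigl(\Omega_0\cap\{T_+(a_0+Y)>\tau\}\bigr)\le\exp\bigl(-c\lambda_0^{-2}+C\tau^{-4/5}\bigr)\le\exp\bigl(-\tfrac c2\lambda_0^{-2}\bigr).
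\]
Taking $r=\alpha^*$ proves (ii).

For (iii), choose $r$ with $M(Q)+r\le R^2$. When $\lambda_0$ is small, the event $\Omega_0\cap\{T_+(a_0+Y)\le\tau\}$ has probability at least $p_0=\frac12\mathbb P(M(Y)\le r/4)>0$. The bound on the density with respect to $\mu$ gives
\[
\mu\bigl(\|u_0\|_{L^2}\le R,\ T_+\le\tau\bigr)\ge p_0\exp(-C\lambda_0^{-2}).
\]
This proves (iii) for small $\tau$, and hence for all $\tau\le1$.

\medskip\noindent\emph{Proof of (iv).}
The measures $\rho$ and $\mu$ have the same null sets. Let
\[
U_n=\{u_0\in\cB:\ T_+=\infty,\ n<T_-\le n+1\},\qquad n\ge0 .
\]
Since $\Phi_n(U_0)\subset U_n$, Lemma \ref{lem:inv} gives $\rho(U_0)\le\rho(U_n)$. The sets $U_n$ are disjoint, and by (i) their union has finite measure. So $\rho(U_0)=0$. The reflection $x\mapsto-x$ preserves $\rho$ and reverses time, so Lemma \ref{lem:inv} also holds for the backward flow. As $\Phi_{-n}(U_n)\subset U_0$, every $U_n$ is null. By the same symmetry, $T_+$ and $T_-$ are almost surely both finite or both infinite.

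By \eqref{avg}, for almost every $u_0\in\cB$ with $T_+<\infty$,
\begin{equation}\label{fin}
\int_0^{T_+}W_A(u(t))\,dt<\infty\qquad\text{for all }A\in\mathbb N .
\end{equation}
Fix such a solution. Then \eqref{lyap} shows that $u\in L^5([0,T_+)\times\T)$.

Let $K=K(t)=\|u(t)\|_X$, which tends to infinity as $t\uparrow T_+$. Fix a large exponent $q$, and let $t$ be close to $T_+$. By Theorem \ref{thm:lwp}, applied forward and backward, the solution exists on $J_t=[t,t+K^{-q}]$ and satisfies $K/C\le\|u(t')\|_X\le CK$ there. On $J_t$ we have $\|u_t\|_{H^{-3}}\lesssim K^5$ and $\|u\|_{H^{2/5}}\lesssim K$. Interpolating, and taking $q$ large enough, we get
\[
\|u(t')-u(t)\|_{L^2}\le K^{-1}\qquad(t'\in J_t).
\]

Fix $A\in\mathbb N$. If $u(t')\notin\cG_A$ for all $t'\in J_t$, then the integral in \eqref{fin} is at least $K^{-q}e^{K/C}$. This is impossible for $t$ close to $T_+$. Thus $u(t)$ is within $K^{-1}$ in $L^2$ of an element of $\cG_A$. By Lemma \ref{lem:mod}, for $t$ close to $T_+$,
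\[
\|\epsilon(t)\|_{L^2(I_{\lambda(t)})}\lesssim\delta,\qquad \lambda(t)\le2A^{-2/5}.
\]
The sign $\sigma$ is continuous, hence eventually constant. Since $A$ is arbitrary, $\lambda(t)\to0$, and \eqref{Lq} gives $\|u(t)\|_{L^6}\to\infty$. \qed

\end{document}
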